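\documentclass[english]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\divv}{div}
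\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The optimal averaging lemma for smooth\\ spatially dependent vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, up to the endpoint, velocity averaging gains as many derivatives for a smooth spatially dependent vector field as for constant coefficients: under the non-degeneracy condition of order $\alpha$, the averages belong to $H^s$ for all $s<\alpha/2$. This holds in all dimensions and in the presence of any smooth force. More generally, the optimal gain below $1/2$ is determined by the time that characteristics spend in thin semialgebraic sets. The proof iterates the regularizing operator in order to build an almost extremal function of bounded complexity.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

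This paper determines the regularity gained by velocity averaging when the transport field is smooth and depends on the space variable, see Theorem~\ref{th:main}. Suppose that $f$ and $a\cdot\nabla_xf$ are square integrable and that, for every direction $\sigma$, the velocities for which $|a\cdot\sigma|<\eps$ form a set of measure $O(\eps^\alpha)$. When $a=a(v)$, the Fourier transform shows that the velocity averages of $f$ lie in $H^{\alpha/2}$ \cite{GLPS}; see \cite{DLM,Bezard} for $L^p$ data and singular right-hand sides. When $a=a(x,v)$, the operators attached to different velocities no longer commute. The works closest to the present one are:
\begin{itemize}
\item the compactness theorems of G\'erard \cite{Gerard91} and of Lazar and Mitrovi\'c \cite{LM};
\item the paper \cite{Gerard90} by G\'erard, where a gain of derivatives is obtained for smooth coefficients under the above condition, and the paper \cite{GG} by G\'erard and Golse, which reaches the order $1/2$ under the stronger assumption that the $v$-gradient of the symbol does not vanish on the characteristic set;
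\item the paper \cite{BJ} by Berthelin and Junca, on fields $a(v)$ with a force term;
\item the theory of Radon transforms along curves, where Christ, Nagel, Stein and Wainger \cite{CNSW} obtain some smoothing under a curvature condition, and where sharp $L^2$ bounds are known for one-sided singularities of low order, see Greenleaf and Seeger \cite{GS};
\item the recent preprints \cite{EKM} by Erceg, Karlsen and Mitrovi\'c, which allows rough drifts and sources that are derivatives of measures, and \cite{AGV} by Alphonse, Guelmame and Vovelle, which treats random $C^2$ vector fields.
\end{itemize}
In dimension $d$, the $L^2$ gain of \cite{AGV} is any order below $\frac{\alpha}{4d(2d+\alpha)}$. Both \cite{AGV} and \cite{EKM} point out the gap between their exponents and those of the constant coefficient theory. We close this gap, up to the endpoint, for fields that are smooth in $x$ and $v$. We also show that it cannot be closed if no regularity at all is assumed in the averaging variable.

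\subsection{Main results}

Let $U$ be an open subset of $\R^d_x\times\R^m_v$ and let
\[
	X=a(x,v)\cdot\nabla_x+b(x,v)\cdot\nabla_v
\]
be a real vector field of class $C^\infty$ on $U$. Time, if present, is one of the coordinates of $x$. Given $\psi\in C_c^\infty(U)$, we consider the average
\[
	\varrho_\psi(x):=\int_{\R^m}f(x,v)\psi(x,v)\di v.
\]
We say that $a$ is non-degenerate of order $\alpha\in(0,1]$ if, for every compact set $K\subset U$, there is $C_K>0$ such that, for all $x\in\R^d$, all unit vectors $\sigma\in\R^d$ and all $\eps>0$,
\begin{equation}\label{nd}
	\big|\{v : (x,v)\in K,\ |a(x,v)\cdot\sigma|<\eps\}\big|\le C_K\eps^\alpha .
\end{equation}
Nothing is required of $b$ beyond smoothness. For $p\in(1,+\infty)$, we write $p'=p/(p-1)$ and $p_*=\max(p,p')$.

\begin{theorem}[Averaging lemma]\label{th:main}
Assume \eqref{nd}. Let $p\in(1,+\infty)$, let $k\ge0$ be an integer and let $\tau\in[0,1)$. Suppose that $f\in L^p(U)$ and $g_\beta\in L^p(\R^{d+m})$ satisfy
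\begin{equation}\label{equation}
	Xf=\sum_{|\beta|\le k}(1-\Delta_x)^{\tau/2}\partial_v^\beta g_\beta\quad\text{in }\mathcal D'(U).
\end{equation}
Then
\[
	\|\varrho_\psi\|_{W^{s,p}(\R^d)}\le\kappa\Big(\|f\|_{L^p}+\sum_{|\beta|\le k}\|g_\beta\|_{L^p}\Big)
	\quad\text{for all}\quad 0<s<\frac{\alpha(1-\tau)}{(k+1)p_*},
\]
where $\kappa$ does not depend on $f$ and $g_\beta$. In particular, if $f$ and $Xf$ are in $L^2(U)$, then $\varrho_\psi\in H^s(\R^d)$ for every $s<\alpha/2$.
\end{theorem}

These are the classical exponents of the constant coefficient theory. The dependence on $x$ can also be a source of regularity when \eqref{nd} fails. Let $Y_1,\dots,Y_q$ be smooth vector fields on $\R^d$ whose brackets of length at most $r$ span $\R^d$ at every point, and set $|\xi|_x:=\max_i|Y_i(x)\cdot\xi|$. We weaken \eqref{nd} as follows: for every compact set $K\subset U$, all $x,\xi\in\R^d$ and all $\eps>0$,
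\begin{equation}\label{nd-r}
	\big|\{v : (x,v)\in K,\ |a(x,v)\cdot\xi|<\eps|\xi|_x\}\big|\le C_K\eps^\alpha .
\end{equation}
Condition \eqref{nd} is the case $Y_i=\partial_{x_i}$, $r=1$.

\begin{theorem}[Averaging with brackets]\label{th:brackets}
Assume \eqref{nd-r} and let $p\in(1,+\infty)$. Then, for $0<s<\alpha/(rp_*)$ and for all $f\in L^p(U)$ such that $Xf\in L^p(U)$,
\begin{equation}\label{gain}
	\|\varrho_\psi\|_{W^{s,p}(\R^d)}\le\kappa\big(\|f\|_{L^p(U)}+\|Xf\|_{L^p(U)}\big).
\end{equation}
\end{theorem}

Behind both theorems lies a geometric description of the optimal gain, which requires no non-degeneracy assumption.

\begin{definition}[Thin sets]
A set $E\subset\R^d$ has \emph{complexity at most $D$} if it is a Boolean combination of at most $D$ sets $\{P>0\}$, with $P$ a real polynomial of degree at most $D$. It is \emph{$\delta$-thin} if it contains no open ball of radius $\delta$. We denote by $\mathcal E(D,\delta)$ the class of bounded $\delta$-thin sets of positive measure and of complexity at most $D$.
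\end{definition}

Write $z=(x,v)$ and $\pi(z)=x$, and let $\Phi_t$ be the local flow of $X$. A pair $(K,T)$ is \emph{admissible} if $K\subset U$ is compact and $\Phi_t(z)$ is defined for all $z\in K$ and $t\in[0,T]$. The \emph{sojourn time} in $E\subset\R^d$ is
\[
	\cS_{K,T}(E):=\int_{K\cap\pi^{-1}(E)}\big|\{t\in[0,T] : \pi\Phi_t(z)\in E\}\big|\di z.
\]
Thus $\cS_{K,T}(E)/|E|$ measures the mean time spent in $E$ by a particle that starts in $E$ with a random position and a random velocity.

\begin{theorem}[Optimal exponent]\label{th:criterion}
Let $X$ be any smooth vector field on $U$ and let $s_0\in(0,1/2]$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The estimate \eqref{gain} holds with $p=2$ for all $s\in(0,s_0)$ and all $\psi\in C_c^\infty(U)$.
\item For all $s\in(0,s_0)$, all admissible $(K,T)$ and all $D$, there is $C>0$ such that
\[
	\cS_{K,T}(E)\le C\delta^{2s}|E|\quad\text{for all $\delta\in(0,1)$ and all $E\in\mathcal E(D,\delta)$.}
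\]
\end{enumerate}
\end{theorem}

In \cite{AGV}, the velocity is a point of an abstract probability space $(\Omega,\PP)$. In that generality the order $\alpha/2$ is false, however smooth the field is in $x$. This is a consequence of the recent counterexample to the local Mizohata--Takeuchi conjecture in \cite{CFKOZZ}.

\begin{proposition}\label{prop:rough}
There exist $s_1<1/2$ and a random divergence-free vector field $a$ on $\R^2$ with the following properties. The field and all its derivatives are bounded by deterministic constants, $\PP(|a(x)\cdot\sigma|<\eps)\le C\eps$ for all $x$, all unit vectors $\sigma$ and all $\eps>0$, and the estimate
\begin{equation}\label{false}
	\|\E[f]\|_{H^s(\R^2)}\le\kappa\big(\|f\|_{L^2(\Omega\times\R^2)}+\|a\cdot\nabla_xf\|_{L^2(\Omega\times\R^2)}\big)
\end{equation}
fails for every $s>s_1$.
\end{proposition}

\begin{remark}
For $p=2$ and $k=\tau=0$, the exponents $\alpha/2$ and $\alpha/(2r)$ cannot be increased in general, see the examples in Section~\ref{sec:examples}. We do not obtain the endpoints, and the proof gives no explicit value of $\kappa$. Our regularity assumptions are stronger than those of \cite{AGV,EKM}, whose results are therefore not contained in Theorem~\ref{th:main}.
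\end{remark}

\begin{remark}
As in \cite{CNSW,AGV}, we iterate an operator of the form $\cT^*\cT$. There, one shows that an iterate is smoothing and then takes a root, which divides the gain by the number of iterations. Here the iterates serve only to construct a function on which $\cT$ almost attains its norm at a given frequency. After a Taylor expansion, this function is a parametric integral of a semialgebraic function, so it is tame in the sense of o-minimal geometry. The high frequencies of a tame function are carried by thin sets, and on thin sets the classical order follows from the Cauchy--Schwarz inequality along the characteristics.

The tameness of parametric integrals \cite{CLR,CM} was applied to oscillatory integrals by Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}, whose estimate is used in \cite{HWZ} for planar Mizohata--Takeuchi inequalities with semialgebraic weights. The combination of Yomdin--Gromov parametrizations with Taylor polynomials follows Katz and Rogers \cite{KR}. Integration along characteristics up to a free time, optimized at the end, is the real space method of \cite{GSR,JV}.
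\end{remark}

\paragraph{Notations}
\begin{enumerate}[label={$\cdot$},leftmargin=*,itemsep=0pt,topsep=2pt]
\item We set $n=d+m$. The Lebesgue measure of $E$ is $|E|$, its indicator function is $\one_E$, and $N_\eta(E)=\{x:\dist(x,E)\le\eta\}$.
\item The norm of an operator between $L^2$ spaces is denoted by $\|\cdot\|$.
\item The constants $C$ and $c$ may change from line to line. They may depend on $X$, on $\psi$, and on exponents and complexities fixed beforehand. They never depend on the scale $\delta$, on the time $\ell$, or on the member chosen in a given family of sets.
\end{enumerate}

\section{Proof of the averaging lemma}

We prove Theorems~\ref{th:main} and~\ref{th:brackets} together. The facts on tame sets that we need are stated in Appendix~\ref{app:tame}.

\subsection{Some reductions}\label{sec:reductions}

\paragraph{Localisation.} By linearity and a partition of unity, we may assume that $\psi$ is real and supported in the interior of a closed cube $Q\subset U$. We fix $T\in(0,1]$ so small that $\Phi_t$ is defined near $Q$ for $|t|\le 2T$ and that $\Phi_{-t}(\supp\psi)$ stays in the interior of $Q$ for $0\le t\le T$. We also set
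\[
	K:=\bigcup_{0\le t\le T}\Phi_t(Q),\qquad J_t:=\det\mathrm d\Phi_t .
\]

\paragraph{Duality.} Given a real function $A$ and an $\R^d$-valued map $\gamma$ on $Q\times[0,1]$, define
\[
	\cT_{A,\gamma}w(z):=\int_0^1A(z,t)\,w(\gamma(z,t))\di t,\qquad z\in Q,
\]
and let $\cM_\gamma:=\cT_{1,\gamma}$. Let $w\in C^\infty(\R^d)$. For $0\le t\le T$, the function $H_t=J_t\cdot(\psi\circ\Phi_t)\cdot(w\circ\pi\circ\Phi_t)$ is smooth, is compactly supported in the interior of $Q$, and satisfies $\partial_tH_t=\divv(H_tX)$. For $0<\ell\le T$, an integration by parts gives
\[
	H_0=\frac1\ell\int_0^\ell H_t\di t-\int_0^\ell\Big(1-\frac t\ell\Big)\divv(H_tX)\di t.
\]
Testing against $f$, we obtain
\begin{equation}\label{duality}
	\int_{\R^d}\varrho_\psi w\di x=\int_Q f\,\cT_{A_0,\gamma_\ell}w\di z+\ell\,\big\langle Xf,\cT_{A_1,\gamma_\ell}w\big\rangle,
\end{equation}
where
\[
	\gamma_\ell(z,t):=\pi\Phi_{\ell t}(z),\qquad A_i(z,t):=(1-t)^iJ_{\ell t}(z)\,\psi(\Phi_{\ell t}(z)).
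\]
The maps $\gamma_\ell$, $A_0$ and $A_1$ are bounded in $C^\infty(Q\times[0,1])$ uniformly in $\ell\in(0,T]$.

\paragraph{A semialgebraic frequency cut-off.} Let $\phi:=-\Delta\big[(1-|x|^2)_+^3\big]$. This function is Lipschitz and semialgebraic, it is supported in the closed unit ball, and $\int\phi=0$. Moreover,
\begin{equation}\label{phi hat}
	\widehat\phi(\xi)=|\xi|^2\int(1-|x|^2)_+^3\cos(x\cdot\xi)\di x>0\quad\text{for }0<|\xi|\le1.
\end{equation}
We set $\phi_\delta=\delta^{-d}\phi(\cdot/\delta)$ and $S_\delta w=\phi_\delta*w$. Our task is to bound $\|\cT_{A,\gamma_\ell}S_\delta\|$.

\subsection{Iteration and reduction to thin sets}

Define
\[
	\Lambda_\gamma(D,\delta):=\sup_{E\in\mathcal E(D,\delta)}\frac{\|\cM_\gamma\one_E\|_{L^2(Q)}}{|E|^{1/2}}.
\]
The next proposition is the heart of the proof.

\begin{proposition}[Thin sets control the norm]\label{prop:thin}
Let $(A,\gamma)$ range over a bounded subset of $C^\infty(Q\times[0,1])$. For every $\eps\in(0,1)$, there are $D$, $C$ and $\delta_0>0$ such that
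\[
	\|\cT_{A,\gamma}S_\delta\|\le C\delta^{-\eps}\big(\Lambda_\gamma(D,D\delta)+\delta\big),\qquad 0<\delta\le\delta_0.
\]
\end{proposition}

We first treat indicator functions of tame sets, and then show that they are enough.

\begin{lemma}[Tame sets]\label{lem:sets}
Let $E$ range over a tame family of subsets of a fixed ball, and let $\eps\in(0,1)$ and $L\ge1$. There are $D$, $C$ and $\delta_0>0$, independent of $E$ and $\gamma$, such that, for $0<\delta\le\delta_0$,
\[
	\big\|\cM_\gamma|S_\delta\one_E|\big\|_{L^2(Q)}\le C\delta^{-d\eps}\Lambda_\gamma(D,D\delta)\big(|E|^{1/2}+\delta^L\big).
\]
\end{lemma}

\begin{proof}
Let $F:=E\cap N_{2\delta}(\partial E)$. If the closed ball $\bar B(x,\delta)$ does not meet $\partial E$, then $\one_E$ is constant on it and $S_\delta\one_E(x)=0$. Otherwise $\one_E=\one_F$ on this ball. Hence $|S_\delta\one_E|\le|\phi_\delta|*\one_F$, and Minkowski's inequality yields
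\begin{equation}\label{translates}
	\big\|\cM_\gamma|S_\delta\one_E|\big\|_{L^2(Q)}\le\|\phi\|_{L^1}\sup_{|y|\le\delta}\|\cM_\gamma\one_{F+y}\|_{L^2(Q)}.
\end{equation}

We now cover $F$ by semialgebraic sets. Set $\eta=\delta^{2L}$ and fix an integer $j>2L/\eps$. By \ref{T1}, the sets $F$ form a tame family, $\delta$ being one of its parameters. By \ref{T3}, $F$ is the union of the images of at most $C$ maps $\Psi\colon(0,1)^e\to\R^d$, $e\le d$, with $C^j$ norm at most $C$. Split $(0,1)^e$ into at most $C\delta^{-d\eps}$ cubes of side at most $\delta^\eps$. On such a cube $Q'$, the map $\Psi$ differs from its Taylor polynomial $\tilde\Psi$ of degree $j-1$ by at most $C\delta^{\eps j}$, which is less than $\eta$ for small $\delta$. Let $(F_i)$ be the collection of all the sets $N_\eta(\tilde\Psi(Q'))$. There are at most $C\delta^{-d\eps}$ of them, and
\[
	F\subset\bigcup_iF_i,\qquad F_i\subset N_{2\eta}(F).
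\]
By the Tarski--Seidenberg theorem, the complexity of $F_i$ and of its translates is bounded in terms of $d$ and $j$.

Since $N_{2\eta}(F)\subset F\cup N_{2\eta}(\partial F)$, Lemma~\ref{lem:tube} gives $|F_i|\le|E|+C\eta$. Since $N_{2\eta}(F)\subset N_{4\delta}(\partial E)$, the same lemma shows that $F_i$ is $C\delta$-thin. For $D$ large enough, we thus have $F_i+y\in\mathcal E(D,D\delta)$ for all $y$, and
\[
	\|\cM_\gamma\one_{F+y}\|_{L^2(Q)}\le\sum_i\|\cM_\gamma\one_{F_i+y}\|_{L^2(Q)}
	\le C\delta^{-d\eps}\Lambda_\gamma(D,D\delta)(|E|+C\eta)^{1/2}.
\]
We conclude with \eqref{translates}.
\end{proof}

\begin{lemma}[An almost extremal function]\label{lem:power}
Let $\eps\in(0,1)$ and let $N\ge1+(2d+3)/\eps$ be an integer. Let $W\colon L^2(\R^d)\to L^2(Q)$ have a real Borel kernel which is bounded by $C_0\delta^{-d}$ and supported in $Q\times B(0,R)$, and assume that $\|W\|\ge\delta$. Denote by $B_j(x,y)$ the iterated kernel of $(W^*W)^j$. If $\delta$ is small enough, depending only on $C_0$, $R$, $Q$ and $d$, then there is $y$ such that $u:=B_N(\cdot,y)$ is not zero in $L^2$ and
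\begin{equation}\label{extremal}
	\|Wu\|_{L^2}\ge\delta^\eps\|W\|\,\|u\|_{L^2},\qquad\sup|u|\le\delta^{-2d-4}\|u\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Theta=W^*W$ and $\mu=\|\Theta\|=\|W\|^2\ge\delta^2$. The Hilbert--Schmidt norm of $\Theta^N$ is at least its operator norm $\mu^N$. There is therefore $y\in B(0,R)$ with $\|B_N(\cdot,y)\|_{L^2}\ge c\mu^N$. Set $u_j=B_j(\cdot,y)$, so that $u_{j+1}=\Theta u_j$ and $u=u_N$. Since $\Theta$ is selfadjoint,
\[
	\|u_{j+1}\|_{L^2}^2=\langle u_j,u_{j+2}\rangle\le\|u_j\|_{L^2}\|u_{j+2}\|_{L^2},
\]
so the ratios $\theta_j=\|u_{j+1}\|_{L^2}/\|u_j\|_{L^2}$ are nondecreasing. As $|B_1|\le C\delta^{-2d}$, we get, for small $\delta$,
\[
	\theta_{N-1}^{N-1}\ge\theta_1\cdots\theta_{N-1}=\frac{\|u_N\|_{L^2}}{\|u_1\|_{L^2}}\ge c\mu^N\delta^{2d}\ge\mu^{N-1}\delta^{2d+3}.
\]
Thus $\theta_N\ge\theta_{N-1}\ge\mu\delta^\eps\ge\delta^3$. The first inequality in \eqref{extremal} follows from
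\[
	\|W\|\,\|Wu\|_{L^2}\ge\|\Theta u\|_{L^2}=\theta_N\|u\|_{L^2}\ge\delta^\eps\|W\|^2\|u\|_{L^2}.
\]
For the second one, we write $\sup|\Theta u_{N-1}|\le C\delta^{-2d}\|u_{N-1}\|_{L^2}\le C\delta^{-2d-3}\|u\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
We obtain the estimate with $(n+d+3)\eps$ in place of $\eps$, which is enough.

\medskip
\noindent\textbf{$\triangleright$ Step 1: Polynomial approximation.} Partition $Q\times[0,1]$ into at most $C\delta^{-(n+1)\eps}$ boxes of side at most $\delta^\eps$. Fix one of them, say $\Gamma$, and let $\cT^\Gamma=\cT_{A\one_\Gamma,\gamma}$. Let $j\ge(d+3)/\eps$ be an integer, and let $\tilde A$ and $\tilde\gamma$ be the Taylor polynomials of degree $j-1$ of $A$ and $\gamma$ at the center of $\Gamma$. The operator $W:=\cT_{\tilde A\one_\Gamma,\tilde\gamma}S_\delta$ has the kernel
\begin{equation}\label{kernel}
	(z,y)\mapsto\int_0^1(\tilde A\one_\Gamma)(z,t)\,\phi_\delta(\tilde\gamma(z,t)-y)\di t .
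\end{equation}
This kernel is bounded by $C\delta^{-d}$. Since $\phi$ is Lipschitz, it differs from the kernel of $\cT^\Gamma S_\delta$ by at most $C\delta^{\eps j-d-1}\le C\delta^2$. Both kernels are supported in $Q\times B(0,R)$ for a fixed $R$, so
\begin{equation}\label{approx}
	\|W-\cT^\Gamma S_\delta\|\le C\delta^2.
\end{equation}

\noindent\textbf{$\triangleright$ Step 2: The almost extremal function is tame.} Suppose that $\|W\|\ge\delta$. Fix $N$ as in Lemma~\ref{lem:power} and let $u$ be the function given by that lemma, normalized so that $\|u\|_{L^2}=1$. It is supported in $B(0,R)$.

By \eqref{kernel}, $B_N(x,y)$ is the integral, over finitely many real variables, of a product of $2N$ factors of the form $(\tilde A\one_\Gamma)(z,t)\phi_\delta(\tilde\gamma(z,t)-y')$. Consider as parameters the points $x$ and $y$, the scale $\delta>0$, the corners of $\Gamma$, and the coefficients of $\tilde A$ and $\tilde\gamma$. The product is a semialgebraic function of the integration variables and the parameters jointly. For each value of the parameters, it is bounded and has bounded support. By \ref{T2}, $B_N(x,y)$ is a tame function of the parameters, and this function depends only on $d$, $n$, $j$ and $N$. Consequently the level sets
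\[
	E_\lambda^\pm:=\{x\in B(0,R) : \pm u(x)>\lambda\},\qquad\lambda>0,
\]
belong to a tame family that does not depend on $\delta$, $\Gamma$, $A$ or $\gamma$. We apply Lemma~\ref{lem:sets} to this family with $L=2d+4$, which fixes $D$.

\medskip
\noindent\textbf{$\triangleright$ Step 3: Conclusion.} By \eqref{extremal} and Chebyshev's inequality,
\[
	u=\int_0^{\delta^{-L}}\big(\one_{E_\lambda^+}-\one_{E_\lambda^-}\big)\di\lambda,\qquad|E_\lambda^\pm|^{1/2}\le\min(C,\lambda^{-1}).
\]
Write $\Lambda=\Lambda_\gamma(D,D\delta)$. Since $|\cT^\Gamma w|\le C\cM_\gamma|w|$, Lemma~\ref{lem:sets} gives
\[
	\|\cT^\Gamma S_\delta u\|_{L^2}\le C\delta^{-d\eps}\Lambda\int_0^{\delta^{-L}}\big(\min(C,\lambda^{-1})+\delta^L\big)\di\lambda\le C\delta^{-(d+1)\eps}\Lambda .
\]
Together with \eqref{extremal} and \eqref{approx}, this yields
\[
	\|W\|\le\delta^{-\eps}\|Wu\|_{L^2}\le C\delta^{-(d+2)\eps}(\Lambda+\delta).
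\]
The same bound on $\|W\|$ is trivial when $\|W\|<\delta$. It remains to use \eqref{approx} once more and to sum over the boxes $\Gamma$.
\end{proof}

\subsection{The time spent in a thin set}

The non-degeneracy condition is used only in the following estimate.

\begin{proposition}\label{prop:sojourn}
Assume \eqref{nd-r}. For all $D$ and $\eps>0$, there is $C$ such that
\[
	\Lambda_{\gamma_\ell}(D,\delta)^2\le C\delta^{-\eps}\Big(\frac{\delta^{1/r}}{\ell}\Big)^\alpha,\qquad0<\delta<\frac12,\quad0<\ell\le T.
\]
\end{proposition}

Set $\rho=\delta^{1/r}$. For a word $I=(i_1,\dots,i_j)$ of length $|I|=j\ge0$, let $Y_I$ be the differential operator $Y_{i_1}\cdots Y_{i_j}$. We first cover a thin set by sublevel sets of functions with a large gradient.

\begin{lemma}[Covering]\label{lem:cover}
Let $P$ be a polynomial of degree at most $D'$ whose largest coefficient has modulus $1$. Let $x\in\pi(K)$ be at distance at most $\delta<1$ from a zero of $P$. There are a word $I$ with $|I|<rD'$ and a number $\eta\in2^{\mathbb Z}\cap[c\delta^{D'},C]$ such that $G=Y_IP$ satisfies
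\begin{equation}\label{sublevel}
	|G(x)|\le C\eta,\qquad|\nabla G(x)|_x\ge\eta/\rho .
\end{equation}
The constants do not depend on $P$ or $x$.
\end{lemma}

\begin{proof}
Set $m_j=\rho^j\max_{|I|=j}|Y_IP(x)|$ and $m_*=\max_{1\le j\le rD'}m_j$. By the bracket condition, each $\partial_{x_i}$ is a combination, with smooth coefficients, of the operators $Y_I$ with $1\le|I|\le r$. Hence, for $\nu\ne0$, $\partial^\nu$ is such a combination of the $Y_I$ with $1\le|I|\le r|\nu|$. Since $\delta=\rho^r$, it follows that
\[
	\delta^{|\nu|}|\partial^\nu P(x)|\le Cm_*,\qquad1\le|\nu|\le D'.
\]
Evaluating the Taylor expansion of $P$ about $x$ at a nearby zero, we find that $m_0=|P(x)|\le Cm_*$ too. By the normalization of $P$, one of the numbers $|\partial^\nu P(x)|$, $0\le|\nu|\le D'$, is at least $c$. Therefore $m_*\ge c\delta^{D'}$.

Choose $j\ge1$ with $m_j=m_*$, and a word $(i,I)$ of length $j$ with $|Y_iY_IP(x)|=\rho^{-j}m_*$. Then $G=Y_IP$ satisfies
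\[
	|G(x)|\le\rho^{1-j}m_{j-1}\le C\rho^{1-j}m_*,\qquad|\nabla G(x)|_x\ge\rho^{-j}m_* .
\]
Take for $\eta$ the largest power of $2$ not exceeding $\rho^{1-j}m_*$. Then \eqref{sublevel} holds, and $m_*/2\le\eta\le\rho|\nabla G(x)|_x\le C$.
\end{proof}

The second lemma is a standard consequence of Taylor's formula.

\begin{lemma}\label{lem:1d}
Let $j\ge2$ and let $u$ be a real function with $\|u\|_{C^j([0,1])}\le M$. Then, for all $\eta>0$,
\[
	\int_{\{|u|\le\eta\}}|u'|\di t\le C(j,M)\,\eta\,(1+\eta^{-1/j}).
\]
\end{lemma}

\begin{proof}
The case $\eta\ge1$ is clear. If $\eta<1$, split $[0,1]$ into at most $2\eta^{-1/j}$ intervals of length at most $\eta^{1/j}$. On each of them, a Taylor polynomial $\tilde u$ of degree $j-1$ satisfies $|u-\tilde u|\le M\eta$ and $\int|u'-\tilde u'|\le M\eta$. As $\tilde u$ has at most $j$ intervals of monotonicity, the integral of $|\tilde u'|$ over $\{|\tilde u|\le(1+M)\eta\}$ is at most $2j(1+M)\eta$. Each interval thus contributes at most $C(j,M)\eta$.
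\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sojourn}]
Let $E\in\mathcal E(D,\delta)$. Every point of $E$ is within distance $\delta$ of $\partial E$. The set $\partial E$ lies in the zero set of the product $P$ of the nonzero polynomials that define $E$, and $P$ has degree at most $D'=D^2$. We normalize $P$ and apply Lemma~\ref{lem:cover}: the set $E\cap\pi(K)$, which is the only part of $E$ seen by $\cM_{\gamma_\ell}$, is the union of at most $C\log(1/\delta)$ sets
\[
	F=\{x\in E\cap\pi(K) : \text{\eqref{sublevel} holds}\},
\]
one for each pair $(G,\eta)$. Fix such a set and introduce the weight
\[
	\omega(z):=1+\frac\ell\eta\,|a(z)\cdot\nabla G(x)|,\qquad z=(x,v)\in K.
\]

We first integrate $\omega$ along a characteristic. For $z\in Q$, the function $u(t)=G(\gamma_\ell(z,t))$ is bounded in every space $C^j([0,1])$, uniformly in $z$, $\ell$ and $P$, and $\omega(\Phi_{\ell t}(z))=1+|u'(t)|/\eta$. Since $\eta\ge c\delta^{D'}$, Lemma~\ref{lem:1d} with $j\ge\max(2,D'/\eps)$ gives
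\[
	\int_0^1\one_F(\gamma_\ell(z,t))\,\omega(\Phi_{\ell t}(z))\di t\le1+\frac1\eta\int_{\{|u|\le C\eta\}}|u'|\di t\le C\delta^{-\eps}.
\]
By the Cauchy--Schwarz inequality in $t$, followed by the change of variables $z\mapsto\Phi_{\ell t}(z)$,
\begin{align*}
	\|\cM_{\gamma_\ell}\one_F\|_{L^2(Q)}^2
	&\le C\delta^{-\eps}\int_0^1\int_Q\frac{\one_F(\gamma_\ell(z,t))}{\omega(\Phi_{\ell t}(z))}\di z\di t\\
	&\le C\delta^{-\eps}\int_F\int_{\{v:(x,v)\in K\}}\frac{\mathrm dv}{\omega(x,v)}\di x .
\end{align*}

We then integrate $1/\omega$ in the velocity. Let $x\in F$ and $\xi=\nabla G(x)$. If $1/\omega(x,v)>\lambda$, then \eqref{sublevel} gives
\[
	|a(x,v)\cdot\xi|<\frac{\eta}{\ell\lambda}\le\frac{\rho}{\ell\lambda}|\xi|_x .
\]
By \eqref{nd-r}, and since $\rho/\ell\ge\delta$,
\[
	\int_{\{v:(x,v)\in K\}}\frac{\mathrm dv}{\omega(x,v)}\le C\int_0^1\min\Big(1,\frac{\rho}{\ell\lambda}\Big)^\alpha\di\lambda
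	\le C\Big(\frac\rho\ell\Big)^\alpha\log\frac1\delta .
\]
Summing over the sets $F$, we get $\|\cM_{\gamma_\ell}\one_E\|_{L^2(Q)}^2\le C\delta^{-\eps}\log^3(1/\delta)(\rho/\ell)^\alpha|E|$. As $\eps$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Optimisation}\label{sec:optimisation}

Let $\chi\in C_c^\infty(\R^d)$ be supported in $\{1/4\le|\xi|\le1\}$, and denote by $\chi_\delta$ the Fourier multiplier with symbol $\chi(\delta\xi)$. By \eqref{phi hat}, we have $\chi_\delta=S_\delta\,(\chi/\widehat\phi)_\delta$, where the last factor is bounded on $L^2$ uniformly in $\delta$. Let $A$ stay in a bounded subset of $C^\infty(Q\times[0,1])$. Under \eqref{nd-r}, Propositions~\ref{prop:thin} and~\ref{prop:sojourn} give, for every $\eps>0$ and all small $\delta$,
\[
	\|\cT_{A,\gamma_\ell}\chi_\delta\|\le C\delta^{-\eps}(\delta^{1/r}/\ell)^{\alpha/2},\qquad0<\ell\le T.
\]
The operators $\cT_{A,\gamma_\ell}\chi_\delta$ are uniformly bounded on $L^\infty$, and also on $L^1$ by the change of variables $z\mapsto\Phi_{\ell t}(z)$. The Riesz--Thorin theorem therefore yields
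\begin{equation}\label{key}
	\|\cT_{A,\gamma_\ell}\chi_\delta w\|_{L^{p'}(Q)}\le C\delta^{-\eps}(\delta^{1/r}/\ell)^{\alpha/p_*}\|w\|_{L^{p'}}.
\end{equation}

Now choose $\chi$ real and even, with $\sum_{j\in\mathbb Z}\chi(2^{-j}\xi)=1$ for $\xi\ne0$. We have $\|\varrho_\psi\|_{L^p}\le C\|f\|_{L^p}$. By Littlewood--Paley theory, a bound $\|\chi_\delta\varrho_\psi\|_{L^p}=O(\delta^{s'})$ for small $\delta$ then controls $\varrho_\psi$ in $W^{s,p}$ for all $0<s<s'$.

\begin{proof}[Proof of Theorem~\ref{th:brackets}]
Apply \eqref{duality} to $\chi_\delta w$, with $w\in C_c^\infty(\R^d)$ and $\ell=T$. By \eqref{key},
\[
	\|\chi_\delta\varrho_\psi\|_{L^p}\le C\delta^{\alpha/(rp_*)-\eps}\big(\|f\|_{L^p}+\|Xf\|_{L^p}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Here $r=1$. Let $\delta\le\ell\le T$. Since
\[
	\gamma_\ell(z,t)=x+\ell\int_0^ta(\Phi_{\ell t'}(z))\di t',
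\]
the maps $\ell^{-1}\partial_v\gamma_\ell$ are bounded in $C^\infty$. By induction on $|\beta|$,
\[
	\partial_v^\beta\cT_{A_1,\gamma_\ell}=\sum_{|\nu|\le|\beta|}\ell^{|\nu|}\,\cT_{A_{\beta,\nu},\gamma_\ell}\,\partial^\nu,
\]
where the amplitudes $A_{\beta,\nu}$ are bounded in $C^\infty$. Likewise, $\partial_{x_i}\cT_{A,\gamma_\ell}$ is a sum of operators $\cT_{A',\gamma_\ell}\partial^\nu$ with $|\nu|\le1$. Finally, $\delta^{|\nu|}\partial^\nu\chi_\delta$ is a multiplier of the same type as $\chi_\delta$. For $|\beta|\le k$, the function $h=\partial_v^\beta\cT_{A_1,\gamma_\ell}\chi_\delta w$, extended by zero outside $Q$, thus satisfies by \eqref{key}
\[
	\|h\|_{L^{p'}}+\delta\|\nabla_xh\|_{L^{p'}}\le C\delta^{-\eps}(\delta/\ell)^{\alpha/p_*}(\ell/\delta)^k\|w\|_{L^{p'}}.
\]
By interpolation, $\delta^\tau\|(1-\Delta_x)^{\tau/2}h\|_{L^{p'}}$ obeys the same bound. Inserting \eqref{equation} in \eqref{duality}, we obtain
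\[
	\|\chi_\delta\varrho_\psi\|_{L^p}\le C\delta^{-\eps}\Big(\frac\delta\ell\Big)^{\alpha/p_*}
	\Big(\|f\|_{L^p}+\frac{\ell^{k+1}}{\delta^{k+\tau}}\sum_{|\beta|\le k}\|g_\beta\|_{L^p}\Big).
\]
We take $\ell=T\delta^{(k+\tau)/(k+1)}$, which lies in $[\delta,T]$ for small $\delta$. Then $\ell^{k+1}\le\delta^{k+\tau}$ and $\delta/\ell=T^{-1}\delta^{(1-\tau)/(k+1)}$, which proves the theorem.
\end{proof}

\section{The optimal exponent}

\subsection{Proof of Theorem~\ref{th:criterion}}

\paragraph{From sojourn times to regularity.} Assume (ii), and let $Q$, $T$ and $K$ be as in Section~\ref{sec:reductions}. The pair $(K,T)$ is admissible. Expanding the square and changing $z$ into $\Phi_t(z)$, we get
\[
	\|\cM_{\gamma_T}\one_E\|_{L^2(Q)}^2=\frac2{T^2}\int_0^T\int_t^T\int_Q\one_E(\pi\Phi_t(z))\,\one_E(\pi\Phi_{t'}(z))\di z\di t'\di t\le C\,\cS_{K,T}(E).
\]
Hence $\Lambda_{\gamma_T}(D,\delta)\le C\delta^s$ for all $s\in(0,s_0)$ and all $D$. Proposition~\ref{prop:thin}, which uses no non-degeneracy condition, gives $\|\cT_{A_i,\gamma_T}\chi_\delta\|\le C\delta^{s-\eps}$ for $i=0,1$. We deduce (i) from \eqref{duality} as in Section~\ref{sec:optimisation}.

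\paragraph{From regularity to sojourn times.} Assume (i). Fix $s\in(0,s_0)$ and an admissible pair $(K,T)$. Choose $\psi\in C_c^\infty(U)$, nonnegative and equal to $1$ on $\bigcup_{0\le t\le T}\Phi_t(K)$. Choose also $\zeta\in C_c^\infty(U)$ equal to $1$ near $\supp\psi$. The field $\tilde X=\zeta X$ has a global flow $\tilde\Phi_t$ on $\R^n$, with Jacobian $\tilde J_t$, and $\tilde\Phi_t=\Phi_t$ on $K$ for $0\le t\le T$. Let $\vartheta\in C_c^\infty(\R)$ be nonnegative and equal to $1$ on $[0,2T]$, and set
\[
	\cR w:=\int_\R\vartheta(t)\,\big(\psi\cdot(w\circ\pi)\big)\circ\tilde\Phi_t\di t .
\]
For $G\in C_c^\infty(\R^n)$, we have $\int G\,\cR w=\int\varrho_\psi w$, where $\varrho_\psi$ is the average of
\[
	f=\int_\R\vartheta(t)\,\tilde J_{-t}\,(G\circ\tilde\Phi_{-t})\di t,\quad\text{and}\quad
	\divv(f\tilde X)=\int_\R\vartheta'(t)\,\tilde J_{-t}\,(G\circ\tilde\Phi_{-t})\di t .
\]
The function $\zeta f$ has the same average as $f$. Moreover $\zeta f$ and $X(\zeta f)=\tilde Xf+(X\zeta)f$ are bounded in $L^2$ by $C\|G\|_{L^2}$. By (i) and duality, $\|\cR w\|_{L^2}\le C\|w\|_{H^{-s}}$ for $w\in L^2(\R^d)$.

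Let $E\in\mathcal E(D,\delta)$ and $H=\psi\cdot(\one_E\circ\pi)$. By positivity and the change of variables $z\mapsto\tilde\Phi_t(z)$,
\[
	\|\cR\one_E\|_{L^2}^2\ge\int_0^T\int_0^T\int_{\R^n}H(\tilde\Phi_t(z))\,H(\tilde\Phi_{t+t'}(z))\di z\di t'\di t\ge c\,\cS_{K,T}(E).
\]
It remains to estimate $\|\one_E\|_{H^{-s}}$. Since $E\subset N_\delta(\partial E)$, Lemma~\ref{lem:tube} gives $|E\cap B(x,R)|\le C\delta R^{d-1}$ for $R\ge\delta$. Since $0<2s<1\le d$, the kernel of $(1-\Delta)^{-s}$ is bounded by $C|x|^{2s-d}$, and
\[
	\|\one_E\|_{H^{-s}}^2\le C|E|\sup_x\int_E|x-y|^{2s-d}\di y\le C|E|\Big(\delta^{2s}+\sum_{j\ge0}\delta\,(2^j\delta)^{2s-1}\Big)\le C\delta^{2s}|E|.
\]
This proves (ii).\qed

\subsection{Examples}\label{sec:examples}

\paragraph{Constant coefficients.} Let $a=a(v)$ and $b=0$ on $U=\R^d\times\R^m$, and let $K=\bar B(0,1)\times V$ with $V$ compact. The slab $E=\{|x|<1,\ |x\cdot\sigma|<\delta\}$ is $2\delta$-thin. A particle that starts in $\frac12E$ with $v\in V$ and $|a(v)\cdot\sigma|<\delta$ stays in $E$ for a time at least $c$. Hence
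\[
	\cS_{K,1}(E)\ge c\,|E|\,\big|\{v\in V : |a(v)\cdot\sigma|<\delta\}\big|.
\]
So (i) forces \eqref{nd} to hold for every $\alpha<2s_0$. For instance, if $a=(1,v^j)$ with $j\ge2$, then $\alpha=1/j$ and no gain larger than $\alpha/2$ is possible.

\paragraph{A gain due to brackets.} Let $d=m=2$, $r\ge2$, $a=(v_1,x_1^{r-1}v_2)$ and $b=0$. Condition \eqref{nd} fails at $x_1=0$ for every $\alpha>0$. Condition \eqref{nd-r} holds with $\alpha=1$ for $Y_1=\partial_{x_1}$ and $Y_2=x_1^{r-1}\partial_{x_2}$, so Theorem~\ref{th:brackets} gives every order $s<1/(2r)$ in $L^2$. The box $E=(-\rho,\rho)\times(-\rho^r,\rho^r)$ is $2\rho^r$-thin, and a particle that starts in $\frac12E$ with $|v|\le1$ stays in $E$ up to time $\rho/2$. With $K=[-1,1]^4$ and $\rho<1$, this gives $\cS_{K,1}(E)\ge c\rho|E|$. By Theorem~\ref{th:criterion}, no gain larger than $1/(2r)$ is possible.

\appendix

\section{Tame sets}\label{app:tame}

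A set or a function is called \emph{tame} if it is definable in $\R_{\mathrm{an},\exp}$, the real field with restricted analytic functions and the exponential. This structure is o-minimal \cite{DMM}. A \emph{tame family} of subsets of $\R^d$ is the family of fibers $E_\theta=\{x:(\theta,x)\in\mathbf E\}$ of a tame set $\mathbf E\subset\R^j\times\R^d$. We use the following known facts.

\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} Semialgebraic sets are tame, and tame sets are Borel. Tame families are stable under Boolean operations, projections, translations and dilations. They are therefore stable under taking boundaries and neighborhoods, and the level sets of a tame function with parameters form a tame family. The boundary of a tame subset of $\R^d$ has dimension less than $d$. See \cite{vdD}.
\item\label{T2} Let $F(\theta,y)$ be a semialgebraic function such that $F(\theta,\cdot)$ is integrable for every $\theta$. Then $\theta\mapsto\int F(\theta,y)\di y$ is a polynomial in globally subanalytic functions and their logarithms. In particular, it is tame. See Comte, Lion and Rolin \cite{CLR} and Cluckers and Miller \cite[Theorem~1.3]{CM}.
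\item\label{T3} Let $(E_\theta)$ be a tame family of subsets of a fixed ball and let $j\ge1$. There is $C$ such that each $E_\theta$ is the union of the images of at most $C$ maps $(0,1)^e\to\R^d$, $e\le\dim E_\theta$, of class $C^j$ and with $C^j$ norm at most $C$. This is the Yomdin--Gromov parametrization, in the uniform form proved by Pila and Wilkie \cite[Section~5]{PW}.
\end{enumerate}

The sets of complexity at most $D$ form a tame family. We also need the following well-known volume bound.

\begin{lemma}\label{lem:tube}
For every tame family $(E_\theta)$ of subsets of $\R^d$, there is $C$ such that
\[
	|N_\eta(\partial E_\theta)\cap B(x,R)|\le C\eta R^{d-1}
\]
for all $\theta$, all $x\in\R^d$ and all $0<\eta\le R$. In particular, $N_\eta(\partial E_\theta)$ is $C'\eta$-thin for some $C'$ independent of $\theta$ and $\eta$.
\end{lemma}

\begin{proof}
The sets $R^{-1}(\partial E_\theta-x)\cap B(0,3)$ form a tame family with parameters $(\theta,x,R)$, and they have dimension less than $d$. By \ref{T3} with $j=1$, each of them is covered by at most $C(R/\eta)^{d-1}$ balls of radius $\eta/R$. Doubling these balls and rescaling gives the estimate. When $R/\eta$ is large, its right-hand side is smaller than $|B(x,R)|$, which proves the last claim.
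\end{proof}

\section{Vector fields with a rough law}

In this appendix, we prove Proposition~\ref{prop:rough}. For $y\in\R^2$, write $P_y(t)=y_1t+y_2t^2$. We use the theorem of Cairo, Gottlieb Fenves, Kova\v{c}, Oliveira, Zakharov and Zhang \cite[Theorem~1.3]{CFKOZZ} in the case of the parabola. It provides $c_0>0$ with the following property. For all large $R$, there are a function $u_R$ with $\|u_R\|_{L^2(-1,1)}=1$ and a weight $W_R\ge0$ supported in $B(0,R)\subset\R^2$, whose integral over each line is at most $1$, such that
\begin{equation}\label{MT}
	\int_{\R^2}\Big|\int_{-1}^1u_R(t)e^{iP_y(t)}\di t\Big|^2W_R(y)\di y\ge R^{c_0}.
\end{equation}

\noindent\textbf{$\triangleright$ Step 1: The field.} Let $\Omega$ be the unit disc and let $\mu_R$ be the measure with density $RW_R(Rv)$ on $\Omega$. The line integrals of this density are at most $1$, so a strip of width $\eps$ has $\mu_R$-measure at most $\eps$. In particular $\mu_R(\Omega)\le2$. For $j_0$ large, define
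\[
	\PP:=Z^{-1}\sum_{j\ge j_0}j^{-2}\mu_{2^j},\qquad a(x,v):=\big(1,\ v_1+2v_2\,\theta(x_1)\big),\quad v\in\Omega.
\]
Here $Z$ normalizes the total mass, and $\theta\in C_c^\infty(\R)$ satisfies $\theta(t)=t$ for $|t|\le2$. This field is divergence-free and bounded with all its derivatives.

Let $|\sigma|=1$. If $|\sigma_2|$ is smaller than a fixed constant, then $|a\cdot\sigma|\ge1/2$. Otherwise, $\{v:|a(x,v)\cdot\sigma|<\eps\}$ is contained in a strip of width $C\eps$. In both cases $\PP(|a(x)\cdot\sigma|<\eps)\le C\eps$.

\medskip
\noindent\textbf{$\triangleright$ Step 2: The test functions.} Let $R=2^j$ and $\lambda(v):=\int_{-1}^1u_R(t)e^{iRP_v(t)}\di t$. By \eqref{MT},
\begin{equation}\label{lower}
	\E\big[|\lambda|^2\big]\ge Z^{-1}j^{-2}R^{c_0-1}.
\end{equation}
Take $\zeta_1\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, $\zeta_2\in C_c^\infty(\R)$ equal to $1$ on $[-3,3]$, and $\zeta_3\in C_c^\infty(-1,1)$ with integral $1$. Extend $u_R$ by zero and set
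\[
	f=\lambda(v)\,\zeta_1(x_1)\,\zeta_2(x_2-P_v(x_1))\,e^{iR(x_2-P_v(x_1))},\qquad
	w=u_R(x_1)\,\zeta_3(x_2)\,e^{iRx_2}.
\]
The function $x_2-P_v(x_1)$ is a first integral of $a$ on $\{|x_1|\le2\}$, so the right-hand side of \eqref{false} is at most $C\,\E[|\lambda|^2]^{1/2}$. On the support of $w$, the cut-offs $\zeta_1$ and $\zeta_2$ are equal to $1$, whence
\[
	\int_{\R^2}\overline{\E[f]}\,w\di x=\E\big[|\lambda|^2\big].
\]
Finally, $\|w\|_{H^{-s}}\le CR^{-s}$ for $s\ge0$, because of the oscillation in $x_2$. If \eqref{false} holds for some $s\ge0$, it follows that $\E[|\lambda|^2]\le CR^{-2s}$. Comparing with \eqref{lower} and letting $j\to+\infty$, we obtain $s\le(1-c_0)/2$. The proposition follows with $s_1=\max(0,(1-c_0)/2)$.\qed

\end{document}
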